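\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{teor}{Theorem}[section]
\newtheorem{prop}[teor]{Proposition}
\newtheorem{lem}[teor]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[teor]{Definition}
\newtheorem{remark}[teor]{Remark}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathcal H}
\newcommand{\TT}{\mathcal T}
\newcommand{\NN}{\mathcal N}
\newcommand{\BB}{\mathcal B}
\newcommand{\bk}{\mathbf k}
\newcommand{\bu}{\mathbf u}
\newcommand{\ii}{\mathrm i}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\jp}[1]{\langle #1\rangle}

\begin{document}
\title{\bf Unbounded growth of Sobolev norms\\ for the cubic Wave equation on $\T^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the defocusing cubic Wave equation $u_{tt}-\Delta u+u^3=0$ on the square torus $\T^2$. For every $s>5$ we construct real initial data, arbitrarily small in $H^s\times H^{s-1}$, such that the norm of the solution in this space tends to infinity as $t\to+\infty$. No potential, forcing or external parameter is used. The solutions follow an infinite chain of KAM tori of the one-dimensional equation. Each transition is governed by a ladder of three-wave interactions, which is put in exact resonance by adjusting the actions of the preceding torus.
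\end{abstract}

\tableofcontents

\section{Introduction}

The energy of a defocusing Hamiltonian PDE on a compact manifold controls one Sobolev norm and says nothing about the higher ones. Their growth measures the migration of energy towards high Fourier modes. Bourgain included the existence of unbounded orbits in his list of problems \cite{Bo2}.

Most known results concern equations of Schr\"odinger type, and they are of two kinds. Those of the first kind give large but finite growth, with a datum that depends on the prescribed growth \cite{CKSTT,GK,GHHMP}. Those of the second kind give a single unbounded orbit. Such orbits were found for modified nonlinearities \cite{Ha}, for the Szeg\H{o} equation \cite{GG} and on $\R\times\T^d$ \cite{HPTV}. Very recently Chen obtained them for the half-wave equation \cite{C3} and for the cubic Schr\"odinger equation on $\T^2$ \cite{C1}; a version with smooth data is announced in \cite{C2}.

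Much less is known for second order wave equations. Growth has been obtained by designing the linear operator or the nonlinearity \cite{Bo1,Gi}, and over finite times on Schwarzschild--AdS spacetimes \cite{KM}. Giuliani, Guardia, Martin and Pasquali \cite{GGMP} studied the cubic Wave equation on $\T^2$ with the aim of carrying \cite{CKSTT} beyond the Schr\"odinger equation. The exchanges of energy they describe last a finite time and involve modes of almost equal length, so Sobolev norms do not grow. They also point out two obstructions to growth. The resonant system lacks the integrable subsystems used in \cite{CKSTT}, and the tori one would like to connect lie on different energy levels.

Does the cubic Wave equation nevertheless have unbounded orbits? We prove that it does.

\subsection{Main results}

Consider
\begin{equation}\label{wave}
u_{tt}-\Delta u+u^3=0,\qquad u(t,x)\in\R,\qquad x=(x_1,x_2)\in\T^2=(\R/2\pi\Z)^2 .
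\end{equation}
We write $\bu=(u,u_t)$ and $\HH^\sigma=H^\sigma\times H^{\sigma-1}$, with norm $\|\cdot\|_\sigma$ and distance $\dist_\sigma$. It is classical that \eqref{wave} defines a continuous global flow on $\HH^\sigma$ for $\sigma\ge1$.

\begin{teor}\label{thm:main}
Let $s>5$ and $\delta>0$. There is a solution $\bu\in C(\R;\HH^s)$ of \eqref{wave} such that
\[
\|\bu(0)\|_s\le\delta,\qquad \lim_{t\to+\infty}\|\bu(t)\|_s=+\infty .
\]
\end{teor}

This follows from an instability theorem. The functions of $x_1$ alone form an invariant subspace. In it we consider linearly stable KAM tori satisfying nonresonance and twist conditions, which we call \emph{admissible} (Definition \ref{def:adm}). Almost every small spatially constant solution is an admissible torus (Lemma \ref{lem:base}), and there are admissible tori of arbitrarily large dimension (Proposition \ref{prop:add}).

\begin{teor}\label{thm:tori}
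Let $s>5$, let $\TT$ be an admissible torus and let $\delta>0$. There is a solution of \eqref{wave} such that
\begin{equation}\label{follow}
\dist_s(\bu(0),\TT)\le\delta,\qquad \sup_{t\ge0}\dist_{s-1}(\bu(t),\TT)\le\delta,
\end{equation}
and $\|\bu(t)\|_s\to\infty$ as $t\to+\infty$.
\end{teor}

When \eqref{follow} holds we say that $\bu$ \emph{$\delta$-follows} $\TT$. From now on $s>5$ is fixed.

\paragraph{Comments to Theorems \ref{thm:main} and \ref{thm:tori}}
\begin{itemize}
\item {\bf Higher dimensions:} Theorem \ref{thm:main} also holds on $\T^d$, $d\ge3$, by taking functions of two variables.
\item {\bf Finite growth from smooth data:} By density and continuity of the flow, there are smooth solutions which start arbitrarily small in $\HH^s$ and reach any prescribed size.
\item {\bf What is not proved:} The datum depends on $s$ and we do not claim that it is smooth. We obtain no rate of growth and do not treat $1<s\le5$. The number $5$ comes from our error estimates, and we do not expect it to be optimal.
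\end{itemize}

\subsection{Relation with the Schr\"odinger equation}

The architecture of the proof is the one introduced by Chen \cite{C1}. A one-dimensional solution mediates three-wave interactions among high modes, and a separate harmonic tunes each triad. Each transfer converges exponentially to a new one-dimensional solution, which allows transfers to be concatenated. The transverse instability of one-dimensional tori goes back to \cite{GHHMP}.

Both papers rely on the integrability of the one-dimensional Schr\"odinger equation. This tool is not available for \eqref{wave}, and each final state has to be built by KAM theory. Iterating a KAM theorem to add sites is an idea of P\"oschel \cite{P2}, carried out without external parameters in \cite{BGR}. Here, however, the new amplitudes cannot be taken as small as one likes. The new torus has to be far from the old one in $\HH^s$, and its frequencies are prescribed almost exactly. Moreover, waves travelling in the same direction are almost completely resonant. We handle this by adding one or two very small waves travelling in the opposite direction, which restore transversality in the Melnikov conditions.

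The resonant model is also different from the trees of \cite{C1}. It is a ladder of almost parallel waves whose final state attracts within a real invariant subspace.

\section{Heuristics and description of the paper}

Theorem \ref{thm:tori} is obtained by iterating the following statement.

\begin{prop}[Transition]\label{prop:trans}
Let $\TT$ be admissible, $\delta,M>0$ and $Q_0\in\mathbb N$. There are an admissible torus $\TT'$, a multiple $Q$ of $Q_0$ and constants $\delta',C,c>0$ with the following properties.
\begin{itemize}
\item[(a)] If $\dist_{s-1}(\mathbf w,\TT')\le2\delta'$, then $\|\mathbf w\|_s\ge M$.
\item[(b)] Let $\bu'$ be a solution which is $2\pi/Q$-periodic in $x_2$ and $\delta'$-follows $\TT'$. Then there is a solution $\bu$ with the same periodicity which $\delta$-follows $\TT$ and satisfies $\|\bu(t)-\bu'(t)\|_{s-1}\le Ce^{-ct}$ for $t\ge0$.
\end{itemize}
\end{prop}

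The proof uses a large frequency $N$ and the quantities
\[
A=N^{-s},\qquad \lambda=A/N,\qquad \ell_N=\log^2N .
\]
They are the amplitude of the new modes, the rate of the transfer and a Fourier cutoff.

\paragraph{Step 1:} In Sections \ref{sec:tori} and \ref{sec:add} we show that one can add to an admissible torus finitely many modes of frequency of order $N$ and amplitude of order $A$. This produces $\TT'$.

\paragraph{Step 2:} Around a solution $U$ on $\TT$ the equation has the quadratic term $3Uw^2$. If $N=Q^2$, a mode $(\beta N,\pm Q)$ has length $\beta N+1/(2\beta)+O(1/N)$. Triads formed by two such modes and a horizontal one therefore miss resonance by a quantity of order one, which a frequency of $U$ can compensate. In Section \ref{sec:red} we make a ladder of $L+1$ triads exactly resonant by moving $L+1$ frequencies of $\TT$. In Section \ref{sec:dyn} we show that the ladder moves a fixed fraction of the energy of $L+2$ modes into a single mode, whose frequency is larger by a factor $\gtrsim\sqrt L$.

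\paragraph{Step 3:} In Section \ref{sec:proof} we correct this orbit to a true solution for all $t\ge0$. Some accidental resonances survive in the linearized equation. We do not exclude them. Instead we show that their main part has bounded trace norm, which leaves a spectral gap.

\paragraph{Notation.} Implicit constants are independent of $N$. They may depend on $s$, on the torus and on everything else chosen before $N$. We write $X\lessapprox Y$ for $X\le N^{o(1)}Y$, and $\jp\xi=\max(1,|\xi|)$.

\section{Admissible tori}\label{sec:tori}

\subsection{Hamiltonian formalism}

We write
\[
\bu=\mathsf W(a):=2\operatorname{Re}\sum_{\xi\in\Z^2}a_\xi\,(1,\ii\jp\xi)\,e^{-\ii\xi\cdot x}
\]
and use the equivalent norms $\|\mathsf W(a)\|_\sigma^2=\sum\jp\xi^{2\sigma}|a_\xi|^2$. Let $H$ be the energy, computed with normalized measure. The equation is $\dot a_\xi=\frac{\ii}{2\jp\xi}\partial_{\bar a_\xi}H$. In particular
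\begin{equation}\label{eqa}
\dot a_\xi=\ii|\xi|a_\xi+\frac{\ii}{2|\xi|}(u^3)_\xi,\qquad \xi\ne0,
\end{equation}
where $(\cdot)_\xi$ is the coefficient of $e^{-\ii\xi\cdot x}$. We denote by $\{F,G\}$ the derivative of $F$ along the flow of $G$. The modes $(j,0)$ are called \emph{axial} and are denoted by $j$. The others are \emph{transverse}.

Fix distinct axial sites $\bk\in\Z^n$, one of which is $0$. We use action-angle variables $(\theta,y)\in\T^n\times\R^n$ for these sites and complex variables $v_\xi$ for the other modes. Put $v^+=v$, $v^-=\bar v$ and $I_\xi=2|\xi||v_\xi|^2$. The monomial
\begin{equation}\label{mono}
e^{\ii\ell\cdot\theta}y^{\mathbf m}v_{\xi^1}^{\sigma_1}\cdots v_{\xi^d}^{\sigma_d}
\end{equation}
has \emph{degree} $2|\mathbf m|+d$, \emph{momentum} $\mu=(\bk\cdot\ell,0)+\sum\sigma_i\xi^i$, and the \emph{parity} of $d+\sum\ell_i$. For a series with kernels $F_{\ell,\mathbf m,d}(\sigma,\xi)$, symmetric in the pairs $(\sigma_i,\xi^i)$, set
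\[
\|F\|_{\rho,r}=\sum_{\ell,\mathbf m,d}e^{\rho|\ell|}r^{2|\mathbf m|+d}\sup_{\sigma,\xi}|F_{\ell,\mathbf m,d}(\sigma,\xi)| .
\]
The \emph{size} of a series of fixed degree is its norm with $r=1$. All Hamiltonians below are real and even and have zero momentum. In particular, \emph{their monomials of odd degree have $\ell\ne0$}.

This norm is an algebra norm. If $G$ has zero momentum, the index contracted in a term of $\{F,G\}$ is determined by the remaining ones. Hence the Cauchy estimates for majorant norms hold as in finite dimension:
\[
\|\{F,G\}\|_{\rho-\epsilon,(1-\epsilon)r}\le C(\epsilon r)^{-2}\|F\|_{\rho,r}\|G\|_{\rho,r},
\]
and the Lie series of $F$ converges on the smaller domain if $\|G\|_{\rho,r}\le c(\epsilon r)^2$.

For given $(\ell,\mathbf m,d)$, the $v_\xi$ component of the vector field of $G$ is bounded by a multiple of $|\xi|^{-1}$ times a convolution of $d-1$ copies of $|v_\xi|+|v_{-\xi}|$, shifted by $\bk\cdot\ell$. Thus the vector field is analytic on a ball of $\ell^1$ and gains one derivative. We measure it in the norms
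\[
|v|_\sigma^2=\sum(1+|\xi|/N)^{2\sigma}|v_\xi|^2,\qquad \sigma=s-1,\ s .
\]
Since $(1+|\xi|/N)/|\xi|\le2$, its $|\cdot|_s$ norm is controlled by
\begin{equation}\label{tame}
|w_1*\dots*w_d|_{s-1}\le C^d\sum_i|w_i|_{s-1}\prod_{j\ne i}\|w_j\|_{\ell^1}.
\end{equation}

A \emph{chart} is an analytic symplectic diffeomorphism $\Phi$ from a neighborhood of $\{y=0,v=0\}$ onto an open set of axial states in $\HH^1$, of the form
\begin{equation}\label{chart}
a_j=v_j+\jp j^{-1}g_j(\theta,y,v).
\end{equation}
Here $g_j$ is odd and has momentum $j$, the series $g=\sum g_j$ has finite norm, and the term $v_j$ is absent if $j$ is a site. This form is preserved by the flows above, by small translations of $y$, and by passing to action-angle variables in further modes. Charts are extended by the identity on the transverse modes.

We denote by $\mathsf u=\sum(a_\xi+\bar a_\xi)$ the value $u(0)$, seen as a series. Then $(u^3)_\xi$ is the part of $\mathsf u^3$ with momentum $\xi$. The \emph{profile} of the chart is $U(\theta)=\mathsf u(\theta,0,0)$.

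\subsection{Definition and first examples}

Given $\NN=\omega\cdot y+\sum\Omega_\xi I_\xi$, the \emph{frequency} of \eqref{mono} is $\phi=\omega\cdot\ell+\sum\sigma_i\Omega_{\xi^i}$. For axial monomials we call \emph{Melnikov divisors} the numbers
\[
\phi\quad\text{with }\mu=0,\ d\le2\quad\text{(first kind)},\qquad\qquad \phi\pm\mu\quad\text{with }d\le1\quad\text{(second kind)}.
\]

\begin{defi}\label{def:adm}
A torus $\TT=\Phi(\{y=0,v=0\})$, where $\Phi$ is a chart, is \emph{admissible} if the following conditions hold on the axial subspace.
\begin{itemize}
\item[(A1)] Up to a constant, $H\circ\Phi=\NN+P$, where $P$ has finite norm and degree at least $3$. The numbers $|j|(\Omega_j-|j|)$ lie between two positive constants.
\item[(A2)] For some $\gamma>0$ and $\tau\ge1$, all Melnikov divisors with $\ell\ne0$ have modulus at least $\gamma|\ell|^{-\tau}$.
\item[(A3)] After the monomials $e^{\ii\ell\cdot\theta}y_iv_j^\pm$ are removed by a Birkhoff step, the averaged term $\frac12By\cdot y$ is nondegenerate.
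\item[(A4)] For each $d$ there are $c_d,\tau_d>0$ such that $|F(\omega)|\ge c_dh^{-\tau_d}$ for every nonzero integer polynomial $F$ of degree at most $d$ with coefficients bounded by $h$.
\end{itemize}
\end{defi}

Almost every $\omega$ satisfies (A4), by the Borel--Cantelli lemma. We always take $\tau\ge\tau_1$.

\begin{remark}\label{rem:count}
Suppose that the frequencies depend on a parameter in a ball, with $\Omega_j=|j|+O(1/|j|)$ uniformly. Fix $\ell\ne0$, and suppose that each Melnikov divisor with this $\ell$ has modulus less than $\epsilon$ on a set of relative measure at most $\Theta\epsilon$, for all $\epsilon<1$.

Take a small $\epsilon_\ell\le((|\omega|+|\bk|)|\ell|)^{-1}$ and require $|(\omega\pm\bk)\cdot\ell|\ge\epsilon_\ell$. A divisor with an index $|j|\ge C/\epsilon_\ell$ either has modulus larger than $1$ or is within $\epsilon_\ell/2$ of one of these two numbers. There are $O(1/\epsilon_\ell)$ other divisors. So all divisors with this $\ell$ have modulus at least $\epsilon_\ell^2$, outside a set of relative measure $O(\Theta\epsilon_\ell)$. With $\epsilon_\ell=\epsilon_0|\ell|^{-n-1}$, the total measure excluded is $O(\Theta\epsilon_0)$.
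\end{remark}

The next lemma uses a spatially constant solution as an effective mass, as in \cite{Yu}.

\begin{lem}\label{lem:base}
For almost every small $h>0$, the orbit of $\ddot z+z^3=0$ with energy $h$ is an admissible torus.
\end{lem}

\begin{proof}
Here $n=1$ and $\bk=0$. The energy is a multiple of $I_0^{4/3}$, where $I_0$ is the action, and $\omega=ch^{1/4}$. The linearized equation for the mode $j\ne0$ is Lam\'e's equation $\ddot w+Ww=0$, with $W=j^2+3z^2$. Following Hermite, one checks that
\[
F=1+\frac{9z^4-6j^2z^2}{4(j^4-9h)}\qquad\text{solves}\qquad \dddot F+4W\dot F+2\dot WF=0 .
\]
Hence $C_j^2=WF^2+F\ddot F/2-\dot F^2/4$ is constant, and
\[
(|j|F/C_j)^{1/2}\exp\Big(\ii\int_0^tC_j/F\Big)=e^{\ii\Omega_jt}\psi_j(\omega t)
\]
is a Floquet solution with the same Wronskian as $e^{\ii|j|t}$. Here $\Omega_j$ is the mean of $C_j/F=|j|+3z^2/(2|j|)+O(h|j|^{-3})$. The function $\psi_j$ is $\pi$-periodic and equals $1+O(1/|j|)$ on a complex strip.

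The substitution $(u)_j=\psi_j(\theta)v_j+\bar\psi_j(\theta)\bar v_{-j}$, with the corresponding formula for $u_t$, is symplectic for each $\theta$. Adding to the action the usual quadratic form in $v$, whose kernel is bounded, we obtain a chart satisfying (A1). There are no monomials linear in $v$, so (A3) holds.

By scaling, $\Omega_j=|j|f(\omega^2/j^2)$ with $f$ analytic, and so $\partial_\omega\Omega_j=O(\omega)$. Every Melnikov divisor therefore has $\omega$-derivative $\ell+O(\omega)$. Remark \ref{rem:count} gives (A2) for almost every $\omega$.
\end{proof}

\subsection{Moving the actions}

We shall perform several normal form procedures with finitely many steps, each procedure losing at most half of the width $\rho$. A series is \emph{negligible} if its norm with $r\asymp N^{-4}$ is $O(N^{-R})$, where $R$ can be made as large as needed by increasing the fixed number of steps. No other power of $N$ depends on this number. Fourier tails $|\ell|>\ell_N$ are negligible.

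Fix an admissible torus, denote its frequencies by $\omega^*,\Omega_j^*$, and put $\alpha=\omega^*-\bk$. By (A1) and (A2) we can remove, up to any fixed degree, the axial monomials with $d\le2$ which are not functions of the actions. We then replace $y$ by $\eta+y$, where $|\eta|\le N^{-1/2}$, and call the resulting chart $\Phi_\eta$. On the axial subspace, up to a constant and a negligible term,
\[
H\circ\Phi_\eta=\omega\cdot y+\sum\Omega_jI_j+P,\qquad \omega=\omega^*+B\eta+O(|\eta|^2),\qquad \Omega_j=\Omega_j^*+O(|\eta|/|j|).
\]
The frequencies are polynomials in $\eta$. The series $P$ has degree at least $3$, and its monomials with $d\le2$ depend only on the actions. Both $P$ and $g$ are uniformly bounded on a fixed domain. Condition (A2) still holds for $|\ell|\le2\ell_N$, with $\gamma/2$. By \eqref{chart} and \eqref{tame},
\begin{equation}\label{phys}
\Phi_\eta(\theta,y,v)=\Phi(\theta,0,0)+\mathsf W(v)+o(1)\ \text{ in }\HH^s,\qquad\text{if } y=o(1),\ \ |v|_{s-1}+\|v\|_{\ell^1}\lesssim A .
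\end{equation}

Let $U$ be the profile of $\Phi_\eta$. Put $V=3U^2$ and let $m\asymp1$ be the mean of $V$.

\begin{lem}\label{lem:asym}
Let $|\xi_1|\asymp N$, $|\xi_2|\lesssim N^{1/2}$ and $\Omega=|\xi|+O(1/N)$. Let $\psi=1+o(1)$ on a fixed complex strip. Assume that $w=e^{\ii(\Omega t-\xi\cdot x)}\psi(\omega t-\bk x_1)$ solves
\[
w_{tt}-\Delta w+V(\omega t-\bk x_1)w=0
\]
up to an error $O(N^{-10})$ on that strip. Then $\Omega^2=|\xi|^2+m+O(N^{-2})$. If $\xi=(j,0)$, then
\[
\Omega=|j|+\frac m{2|j|}+\frac{m_\pm}{|j|^3}+O(N^{-4}),
\]
where $m_\pm$ is bounded and depends on $j$ only through its sign.
\end{lem}

\begin{proof}
Normalize $\hat\psi_0=1$. Up to the error, the equation reads $d_\ell\hat\psi_\ell=\widehat{V\psi}_\ell$, where $d_\ell=(\Omega+\omega\cdot\ell)^2-|\xi+(\bk\cdot\ell,0)|^2$. For $0<|\ell|\le\ell_N$ and $\pm\xi_1>0$ we have $d_\ell=2|\xi_1|(\omega\mp\bk)\cdot\ell+O(|\ell|^2)$, so $|d_\ell|\gtrsim N|\ell|^{-\tau}$. Substituting repeatedly in the equation with $\ell=0$ gives
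\[
\Omega^2-|\xi|^2=m+\sum\frac{|\hat V_\ell|^2}{d_\ell}+\sum\frac{\hat V_{-\ell}\hat V_{\ell-\ell'}\hat V_{\ell'}}{d_\ell d_{\ell'}}+O(N^{-3}),
\]
with sums over $0<|\ell|,|\ell'|\le\ell_N$. The term of order $1/N$ is odd in $\ell$ and cancels. This proves the first claim. In the axial case we now have
\[
d_\ell=2|j|(\omega\mp\bk)\cdot\ell+m+(\omega\cdot\ell)^2-(\bk\cdot\ell)^2+O(|\ell|/N),
\]
and the same formula gives the second claim.
\end{proof}

The lemma applies to $\Omega_j$ for $|j|\asymp N$, with $\psi$ the coefficient of $v_j$ in $\mathsf u$.

\section{Adding high modes to a torus}\label{sec:add}

Given new sites $K_a$, we form the Melnikov divisors of the enlarged set of sites, assigning to $K_a$ the frequency $\Omega_{K_a}$. Their Fourier index is denoted by $(\ell,p)$. The following lemma is proved in Appendix \ref{app:sites}.

\begin{lem}\label{lem:sites}
Let $\kappa_a$ be finitely many real numbers, algebraically independent over $\mathbb Q$. One can choose odd integers $K_a=\kappa_aN+O(\log N)$ so that the following holds for each fixed $p$, all large $N$ and all $|\eta|\le N^{-1/2}$. A Melnikov divisor with $(\ell,p)\ne0$ and $|\ell|\le2\ell_N$ has modulus
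\[
\gtrsim|\ell|^{-\tau}\ \text{ if }\ell\ne0,\qquad \gtrsim N^{-3}\ \text{ if }\ell=0,\qquad \gtrsim N^{-1}\ \text{ if }\ell=0,\ \mu=0,\ d\le1 .
\]
The same holds for every subset of the new sites.
\end{lem}

\begin{prop}\label{prop:add}
Let $\TT$ be admissible, let $\kappa_0,\dots,\kappa_L>0$ be algebraically independent and let $C_0>1$. For all large $N$ there are sites $K_0,\dots,K_L$ as in Lemma \ref{lem:sites} with the following property. For all $|\eta|\le N^{-1/2}$ and $r_a\in[C_0^{-1},C_0]$ there is an admissible torus $\TT'$, having the $K_a$ among its sites, such that:
\begin{itemize}
\item[(i)] In the chart $\Phi_\eta$, the points of $\TT'$ satisfy $|y|\le A^2$ and $|v-A\sum r_ae^{\ii\varphi_a}\mathbf e_{K_a}|_s\lesssim A^2$. Here $\varphi_a$ is the angle of the site $K_a$ and $\mathbf e_{K_a}$ is the coordinate vector.
\item[(ii)] The frequency of $\varphi_a$ is $K_a+(m+o(1))/(2K_a)$, and the coefficient of $e^{\ii\varphi_a}$ in the profile of $\TT'$ is not zero.
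\end{itemize}
\end{prop}

The rest of this section proves the proposition. We adjoin two \emph{negative} numbers $\kappa_{L+1},\kappa_{L+2}$, keeping algebraic independence, and choose all the $K_a$ by Lemma \ref{lem:sites}. The two extra sites will have amplitude $A^2$. The modes other than the old and new sites are called \emph{external}.

\subsection{Birkhoff normal form and twist}

First we remove the cubic monomials which contain a new site or a factor $|v_j|^2$. They have $\ell\ne0$, so the generator has size $O(1)$. It does not depend on $y$. Put $X_j=|v_j|^2$. After this step, write the part of degree $4$ which depends only on the actions as
\[
\tfrac12By\cdot y+\sum_j\mathsf b_j\cdot y\,X_j+\tfrac12\sum_{i,j}\mathsf c_{ij}X_iX_j,\qquad \mathsf c_{ij}=\mathsf c_{ji}.
\]
All these coefficients are $O(1)$.

\begin{lem}\label{lem:twist}
There are $\mathsf b^*$ and $\mathsf c_j^*$, independent of $a$, such that
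\[
\mathsf b_{K_a}=\mathsf b^*+O(1/N),\qquad \mathsf c_{K_aj}=\mathsf c_j^*-3\delta_{K_aj}+O(1/N)
\]
whenever $j$ is a new site or $|j|\le\frac12\min_b|K_b|$.
\end{lem}

\begin{proof}
Let $K=K_a$. Inserting \eqref{chart} in \eqref{eqa} gives
\[
\partial_{\bar v_K}H-2K^2v_K=(u^3)_K+2\ii\big(\{g_K,H\}-\ii|K|g_K\big).
\]
Let $\mathfrak m$ be a component of $y$ or one of the $X_j$ in the statement. We compare the coefficients of $v_K\mathfrak m$ with $\ell=0$. On the left we find the quantity to be computed.

The last term contributes $O(1/N)$. To see this, split $g_K$ and $H$ by degree.
\begin{itemize}
\item In $\{g_K^{(3)},\NN\}-\ii|K|g_K^{(3)}$ the coefficient carries the factor $\Omega_K-|K|$.
\item The bracket $\{g_K^{(2)},H^{(3)}\}$ does not contribute, because $H^{(3)}$ has no factor $y$, $v_K$ or $X_j$.
\item In $\{g_K^{(1)},H^{(4)}\}$ a contracted index has modulus $|K|+O(|\ell|)$, which gains $1/N$. The part coming from $(\theta,y)$ has zero mean, because $\partial_yH^{(4)}$ does not depend on $\theta$.
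\item The term $g_K^{(0)}$ has $|\ell|\gtrsim N$ and is exponentially small.
\end{itemize}

By \eqref{chart}, the monomials of $\mathsf u-\sum(v_i+\bar v_i)$ with momentum of order $N$ have coefficients $O(1/N)$. Hence, if $\mathfrak m\ne X_K$, the factor of $\mathsf u^3$ which contains $v_K$ may be replaced by $v_K$ itself. The result is the coefficient of $\mathfrak m$ in $3\mathsf u^2$. We take this coefficient as the definition of $\mathsf b^*$ and $\mathsf c_j^*$.

If $\mathfrak m=X_K$, we may replace $\mathsf u$ by $U+v_K+\bar v_K+W(\theta)X_K$ for some $W$. The coefficient of $v_KX_K$ in $\mathsf u^3$ is then $3+6\int UW$. That of $X_K$ in $3\mathsf u^2$ is $6+6\int UW$.
\end{proof}

We continue the normal form up to a large fixed degree, removing the monomials with at most two external factors which are not functions of the actions. By Lemma \ref{lem:sites} and induction, for $d\ge4$ the terms of degree $d$ have size $O(N^{3(d-4)})$ and the generator of degree $d$ has size $O(N^{3(d-3)})$. Up to a negligible term we obtain
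\begin{equation}\label{bnf}
H=h(y,X)+\sum_{j\text{ external}}\Omega_j(y,X)I_j+P',\qquad X=(X_{K_a})_a,
\end{equation}
where every monomial of $P'$ has at least three external factors. Consider points with $y=O(A^5)$ and $v=O(A)$ supported on the new sites. The whole transformation moves them by $O(A^2)$ in $|v|_s$, by $O(A^3)$ in $y$ and by $O(N^3A^2)$ in $\theta$.

Let $X^0$ have components $A^2r_a^2$ for $a\le L$ and $A^4$ for the extra sites. Since $B$ is invertible, $(\tilde\omega,X)=(\partial_yh,X)$ are coordinates near $(y,X)=(0,X^0)$. They will be our parameters, in the ball $\Pi$ of radius $A^5$ centered at this point.

Let $\tilde\omega_b=\partial_{X_{K_b}}h/(2|K_b|)$ be the new frequencies, and let $D_a$ be the derivative in $X_{K_a}$ at fixed $\tilde\omega$. Lemma \ref{lem:twist}, the symmetry of $\mathsf c$ and the bound $N^6A^2\le N^{-4}$ give a bounded number $\mathsf t$ such that on $\Pi$
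\begin{equation}\label{der}
D_a\tilde\omega_b=\frac{\mathsf t-3\delta_{ab}}{2|K_b|}+O(N^{-2}),\qquad D_a\Omega_j=O(1/|j|),\qquad (D_a-D_b)\Omega_j=O(1/N).
\end{equation}
For $|j|\gtrsim N$ the last estimate follows from the previous one.

With $n'$ new sites, the matrix $(\mathsf t-3\delta_{ab})$ has eigenvalues $-3$ and $n'\mathsf t-3$. For at least one of $n'=L+2$ and $n'=L+3$ we have $|n'\mathsf t-3|\ge1/(2L+6)$. We keep or discard $K_{L+2}$ accordingly. Discarding it does not change $\mathsf t$, since the cubic monomials contributing to $\mathsf c_{K_aK_b}$ contain $K_a$ or $K_b$ and are removed in both cases. Thus $(\mathsf t-3\delta_{ab})$ has a bounded inverse, and there are new sites of both signs.

\subsection{The KAM step}

We use the following KAM lemma. It is of the type proved in \cite{P1}, with the nonresonance conditions stated on the final frequencies as in \cite{BB}. A proof in our norms is given in Appendix \ref{app:kam}. Norms include the Lipschitz constant in the parameter, except in the last assertion.

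\begin{lem}\label{lem:kam}
Given $n,\rho,\tau$ there is $C$ such that the following holds for $\mathsf M\ge C$. Let $\NN+P+E$ be an axial Hamiltonian depending on a parameter, with $\Omega_j\ge1$, $P$ of degree at least $3$ and $E$ of degree at most $2$. Assume that $1/r$, $\|P\|_{\rho,r}$ and the Lipschitz constants of $\omega,\Omega_j$ are at most $\mathsf M$, that $r\le1$, and that $\|E\|_{\rho,r}\le\varepsilon\le\mathsf M^{-C}$.

Then there are Lipschitz functions $\omega^\infty,\Omega_j^\infty$ such that $\omega^\infty-\omega$ and $|j|(\Omega_j^\infty-\Omega_j)$ have norm at most $\sqrt\varepsilon$. At every parameter where they satisfy (A2) with $\gamma=1/\mathsf M$, a convergent composition of Hamiltonian flows, $\sqrt\varepsilon$-close to the identity, conjugates the Hamiltonian to a constant plus $\NN^\infty+P^\infty$. Here $P^\infty$ has degree at least $3$ and $\|P^\infty-P\|_{\rho/2,r/2}\le\sqrt\varepsilon$.
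\end{lem}

For each parameter in $\Pi$ we introduce action-angle variables around the corresponding torus of \eqref{bnf}, with $r=A^3$. The lemma applies with $\mathsf M$ a fixed power of $N$ and $\varepsilon$ negligible. It remains to find parameters satisfying (A2).

For bounded $(\ell,p)$, Lemma \ref{lem:sites} gives the lower bound $cN^{-3}$ on all of $\Pi$, because the frequencies have moved by $O(A^2)$. Let $|(\ell,p)|$ exceed a large constant, and let $\Delta$ be a Melnikov divisor of \eqref{bnf} with $|\Delta|\le2+|(\ell,p)|/N$ somewhere on $\Pi$. We claim that in some fixed direction the derivative of $\Delta$ is $\gtrsim|(\ell,p)|/N$ throughout $\Pi$.

We have $\nabla_{\tilde\omega}\Delta=\ell+O(1+|p|/N)$. This proves the claim unless $|\ell|\lesssim1+|p|/N$, which we now assume. Then $|p|$ is large. Put $t_a=p_a/|K_a|$ and $t_*=\max|t_a|\asymp|p|/N$. By \eqref{der},
\[
(D_a-D_b)\Delta=-\tfrac32(t_a-t_b)+O\big((1+t_*)/N\big).
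\]
This proves the claim if $|t_a-t_b|\ge t_*/2$ for some $a,b$.

In the remaining case all the $p_a$ have the same sign and comparable size. Put
\begin{equation}\label{Ppm}
P_\pm=\sum_{\pm K_a>0}p_a|K_a|,\qquad\text{so that}\qquad \phi\pm\mu=2P_\pm+2\sum_{\pm j_i>0}\sigma_i|j_i|+O(\jp\ell+|p|/N).
\end{equation}
Since there are sites of both signs, $|P_+|\asymp|P_-|\asymp|p|N$. A divisor of the first kind equals both $\phi+\mu$ and $\phi-\mu$, so it has one positive and one negative external index, both of order $|p|N$. A divisor of the second kind has its only external index of that order. Therefore
\[
D_a\Delta=\tfrac12\sum_b(\mathsf t-3\delta_{ab})t_b+O\big(t_*/N+1/(|p|N)\big),
\]
and the claim follows from the invertibility of the matrix.

The final frequencies differ from those of \eqref{bnf} by negligible Lipschitz functions. Hence Remark \ref{rem:count} applies to them with $\Theta=CNA^{-5}$. On a subset of $\Pi$ of positive measure we get (A2), with $1/\gamma$ a fixed power of $N$ and $\tau$ depending only on the number of sites. The frequency map is bi-Lipschitz, so we can also impose (A4).

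Condition (A1) holds because $\Omega_j$ has changed by $o(1/|j|)$. For (A3), note that \eqref{bnf} has no terms linear in the external variables, and that the inverse of the Hessian of $h$ is polynomially bounded in $N$. The final twist matrix differs from this Hessian by a negligible amount.

Finally, (i) follows from the bounds on the transformations. By \eqref{chart} the new profile is $U(\theta)+2A\sum_{a\le L}r_a\cos\varphi_a+o(A)$. Together with Lemma \ref{lem:asym} this gives (ii). \qed

\section{Reduction to the resonant model}\label{sec:red}

We begin the proof of Proposition \ref{prop:trans}. Let $L$ be a large integer, depending only on $s,M,\delta$, to be fixed in \eqref{cost}.

\subsection{The set $\Lambda$}

We first apply Proposition \ref{prop:add} with $\eta=0$, small $r_a$, and ratios $\kappa_0/\kappa_i$ close to $L^{-1/2}$. By \eqref{phys} we get an admissible torus contained in the $\delta/2$-neighborhood of $\TT$ in $\HH^s$. It has $L+1$ odd sites $k_0,\dots,k_L$, with angles $\theta_0,\dots,\theta_L$, such that the coefficient of each $e^{\ii\theta_i}$ in the profile is nonzero and
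\[
\alpha_0>0,\qquad \tfrac12L^{-1/2}\le\alpha_i/\alpha_0\le2L^{-1/2}\quad(1\le i\le L),\qquad\text{where }\alpha_i=\omega_i^*-k_i .
\]
\emph{From now on $\TT$ is this torus}, and it suffices to prove Proposition \ref{prop:trans} for it with $\delta/2$. We take a new large parameter $N=Q^2$, with $Q\in Q_0\mathbb N$, and work on the invariant lattice $\Z\times Q\Z$.

Define
\[
\beta_i=\big(\alpha_0+2(\alpha_1+\dots+\alpha_i)\big)^{-1},\qquad \kappa_0=2\beta_0,\qquad \kappa_i=\beta_{i-1}-\beta_i=2\alpha_i\beta_{i-1}\beta_i .
\]
By (A4) the $\kappa_i$ are algebraically independent. Moreover
\begin{equation}\label{gain}
\max(\beta_L,\kappa_1,\dots,\kappa_L)\le2L^{-1/2}\kappa_0,\qquad \beta_L+\kappa_1+\dots+\kappa_L=\kappa_0/2 .
\end{equation}
Let $K_0,\dots,K_L$ be the sites given by Proposition \ref{prop:add} for these $\kappa_i$. Define integers $J_i=\beta_iN+O(\log N)$ by
\begin{equation}\label{mom}
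2J_0=K_0+k_0,\qquad J_i+K_i=J_{i-1}+k_i ,
\end{equation}
and set
\[
\zeta_i^\pm=(J_i,\pm Q),\qquad \Lambda=\{K_i,\zeta_i^+,\zeta_i^-:0\le i\le L\}.
\]

\subsection{Quadratic normal form and tuning}

In the chart $\Phi_\eta$, the part of $H$ involving transverse modes is $\sum|\xi|I_\xi$ plus a series of bounded norm. Put $\epsilon_N=\ell_N^{-n-\tau-2}$. We remove the transverse monomials $e^{\ii\ell\cdot\theta}v_\xi^\sigma v_{\xi'}^{\sigma'}$ such that
\[
|\ell|\le\ell_N,\qquad \big|\omega^*\cdot\ell+\sigma|\xi|+\sigma'|\xi'|\big|\ge\epsilon_N .
\]
The generator has size $\lessapprox1$. Its flow fixes $\theta$ and the axial $v_j$, is linear in the transverse variables, and adds a quadratic form to $y$. Each contraction of a transverse index gains $1/Q$. So each step reduces the terms to be removed by a factor $\lessapprox1/Q$, and finitely many steps make them negligible. The cubic terms do not depend on $y$, and they change by $\lessapprox1/Q$.

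The part of degree two becomes $\NN+Z$, where
\[
\NN=\omega\cdot y+\sum\Omega_\xi I_\xi,\qquad \Omega_\xi=|\xi|+O(1/|\xi|).
\]
The $\Omega_\xi$ are continuous in $\eta$ and even in $\xi_2$. The term $Z$ has size $O(1)$ and consists of the monomials $e^{\ii\ell\cdot\theta}v_\xi\bar v_{\xi'}$, $\ell\ne0$, which were not removed. Join $\xi$ and $\xi'$ when such a monomial occurs, and call the resulting connected components \emph{clusters}. Modes which do not occur in $Z$ belong to no cluster.

\begin{lem}\label{lem:cluster}
Modes in clusters make an angle $\gtrapprox1$ with the horizontal axis. For any continuous function $\theta(t)$, the linear flow in $v$ generated by $\NN+Z$ is bounded in $|\cdot|_s$, uniformly in time, in $N$ and in $\theta$.
\end{lem}

\begin{proof}
Put $c=\xi_1/|\xi|$. Both endpoints of an edge satisfy $|\omega^*\cdot\ell-c\,\bk\cdot\ell|\le2\epsilon_N$. By (A2) this forces $\bk\cdot\ell\ne0$ and $1-|c|\gtrsim\ell_N^{-\tau-1}$. The values of $c$ on a cluster lie in a connected union of $O(\ell_N^n)$ intervals of length at most $4\epsilon_N$. Since $\xi_2$ is constant on the cluster, $|\xi|=|\xi_2|(1-c^2)^{-1/2}$ varies on it by a factor $1+o(1)$. Finally, the flow preserves the sum of the $I_\xi$ over each cluster.
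\end{proof}

In particular, modes with $|\xi_1|\asymp N$ and $|\xi_2|\lesssim Q$ belong to no cluster. Lemma \ref{lem:asym} therefore applies to their frequencies, again with $\psi$ the coefficient of $v_\xi$ in $\mathsf u$.

We now fix $\eta$ so that
\begin{equation}\label{tune}
\omega_0=2\Omega_{\zeta_0^+}-\Omega_{K_0},\qquad \omega_i=\Omega_{\zeta_i^+}+\Omega_{K_i}-\Omega_{\zeta_{i-1}^+}\quad(1\le i\le L),
\end{equation}
and the other components of $\omega$ equal those of $\omega^*$. This is possible. By \eqref{mom} and the definition of $\beta_i$, the right-hand sides are $\omega_i^*+O(N^{-1}\log N)$, uniformly in $\eta$. By (A3), $\eta$ is a continuous function of $\omega$ on a ball of radius $cN^{-1/2}$ around $\omega^*$. Brouwer's theorem gives a solution.

\subsection{Weak cubic normal form}

We call a cubic monomial \emph{resonant} if it is even, has zero momentum, has an index in $\Lambda$, and satisfies $|\ell|\le\ell_N$ and $|\phi|\le N^{-2}/\log N$. By \eqref{mom} and \eqref{tune}, the \emph{ladder monomials}
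\begin{equation}\label{ladder}
e^{\ii\theta_0}v_{K_0}\bar v_{\zeta_0^+}\bar v_{\zeta_0^-},\qquad e^{\ii\theta_i}v_{\zeta_{i-1}^\pm}\bar v_{\zeta_i^\pm}\bar v_{K_i}\quad(1\le i\le L)
\end{equation}
and their conjugates are resonant.

\begin{lem}\label{lem:res}
For large $N$ the following statements hold.
\begin{itemize}
\item[(i)] A resonant monomial has at least two transverse indices, and none in a cluster. Each of its indices satisfies $|\xi|\gtrsim|\ell|^{-\tau}N\jp{\xi_2/Q}$.
\item[(ii)] The only resonant monomials with at least two factors indexed in $\Lambda$ are \eqref{ladder} and their conjugates.
\item[(iii)] For fixed $\ell$, $i$ and $k\ge1$, at most six resonant monomials have the form $e^{\ii\ell\cdot\theta}v_{K_i}v_\xi^\sigma v_{\xi'}^{\sigma'}$ with $\sigma\xi_2=kQ$.
\end{itemize}
\end{lem}

\begin{proof}
Recall that $\ell\ne0$ by parity.

(i) Lemma \ref{lem:sites} excludes three axial indices, and conservation of momentum excludes exactly two. Let $\zeta\in\Lambda$ and $\xi$ be two of the indices. By the law of cosines, every signed sum of $|\xi|$, $|\zeta|$ and $|\xi\pm\zeta|$ has modulus $\gtrsim\min(|\xi|,N)\sin^2\angle(\xi,\zeta)$. Hence
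\begin{equation}\label{defect}
|\phi|+|\ell|\gtrsim\min(|\xi|,N)\sin^2\angle(\xi,\zeta).
\end{equation}
If $\xi$ is in a cluster, this gives $|\phi|\gtrapprox Q$. If $|\xi_2|=kQ\ne0$ and $|\xi|\le ckN$ with $c$ small, the sine is $\gtrsim kQ/|\xi|$. Then \eqref{defect} gives $|\xi|\gtrsim kN/|\ell|$.

If $\xi=(j,0)$ and $|j|\le cN$, the third index must be $\zeta+O(|j|+|\ell|)$, with the sign opposite to that of $\zeta$. Subtracting the momentum from $\phi$ we get
\[
\phi=(\omega-\bk)\cdot\ell\pm(\Omega_j-j)+O\big((|j|+\ell_N)/N\big).
\]
By (A2) this forces $|j|\gtrsim N|\ell|^{-\tau}$.

(ii) Suppose first that the third index is axial. By (i) the two given indices are $\zeta_i^\pm$ and $\zeta_j^\pm$. Relations \eqref{mom} and \eqref{tune} turn $\phi$ into a divisor of the first kind with $d\le1$, as in Lemma \ref{lem:sites}. So $|\phi|\gtrsim1/N$, unless the third index is a site $K_a$ and all terms cancel. For $i\le j$, the sum of the two modes corresponds to $K_0-\sum_{1\le a\le i}K_a-\sum_{1\le a\le j}K_a$, and their difference to $\sum_{i<a\le j}K_a$. These reduce to a single site only for $i=j=0$ and for $j=i+1$, respectively. Then $\ell$ is determined and we find \eqref{ladder}.

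Suppose now that the third index has $|\xi_2|=kQ$, with $k\in\{1,2\}$. The two given factors have total horizontal momentum $bN+O(\log N)$, where $b$ is an integer combination of the $\beta_j$. If $b=0$, then $|\phi|\gtrsim Q$. Otherwise resonance forces the third index to have positive abscissa, and
\[
\phi=\alpha\cdot\ell+\sum\frac{\pm1}{2\beta_i}-\frac{k^2}{2b}+O(\ell_NN^{-1/2}).
\]
The sum runs over the transverse ones among the two given factors. The main term is a rational function of $\alpha$. By (A4) its modulus is $\gtrapprox1$ unless it vanishes identically. In that case $1/b$ is linear in $\alpha$. Since the $1/\beta_j$ are independent linear forms, $b$ must be a multiple of a single $\beta_j$. Up to conjugation, the possibilities are
\[
\begin{array}{c|ccccc}
b&\beta_i+\beta_i&\beta_0+\kappa_0&\beta_0-\kappa_0&\beta_i+\kappa_i\ (i\ge1)&\beta_{i-1}-\kappa_i\\ \hline
\text{main term}&\alpha\cdot\ell&\alpha\cdot\ell+\alpha_0/3&\alpha\cdot\ell+\alpha_0&\alpha\cdot\ell+\alpha_i&\alpha\cdot\ell-\alpha_i
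\end{array}
\]
The first two never vanish identically. In the last three cases vanishing determines $\ell$, and conservation of momentum gives \eqref{ladder}.

(iii) By (i), $|\xi|,|\xi'|\gtrsim N$. Both abscissae are positive, since otherwise $|\phi|\gtrsim N$. Both are $O(N)$, since $\phi=\alpha\cdot\ell+O(N/\xi_1+N/\xi_1')+o(1)$ and $\alpha\cdot\ell\ne0$. The monomial is determined by $Y=\sigma\xi_1$, and $Y'=\sigma'\xi_1'=-Y-K_i-\bk\cdot\ell$. By Lemma \ref{lem:asym},
\[
\phi=\text{const}+f(Y)+f(Y')+O(N^{-3}),\qquad f(Y)=\operatorname{sign}(Y)\sqrt{Y^2+k^2N+m}.
\]
The second derivative in $Y$ is asymptotic to $k^2N(Y^{-3}+Y'^{-3})$. On each of the three intervals where $Y$ and $Y'$ have fixed signs, it has fixed sign and modulus $\gtrsim N^{-2}$. So each interval contains at most two integers with $\phi=o(N^{-2})$.
\end{proof}

We now remove the nonresonant cubic monomials which have an index in $\Lambda$, solving the homological equation for $\NN+Z$. Monomials without an index in a cluster commute with $Z$. The others have $|\phi|\gtrapprox Q$ by \eqref{defect}, and their class is preserved by $\{Z,\cdot\}$. For them a finite Neumann series solves the equation up to a negligible error. The generator has size $\lessapprox N^2$ and does not depend on $y$. Up to a constant and a negligible term, we arrive at
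\begin{equation}\label{final}
H=\NN+Z+H_{\rm res}+H_{\rm ext}+H_{\ge4}.
\end{equation}
The terms have the following properties.
\begin{itemize}
\item $H_{\rm res}$ and $H_{\rm ext}$ are cubic in $v$, independent of $y$, and of size $O(1)$. The first consists of resonant monomials. The second has no index in $\Lambda$.
\item The part of $H_{\ge4}$ of degree $d$ has size at most $N^{(2+o(1))(d-3)}$. Its terms of degree $4$ which contain $y$ have size $\lessapprox1$.
\end{itemize}
Both transformations of this section preserve the axial subspace. On points with $|v|_{s-1}+\|v\|_{\ell^1}\lesssim A$ they move $v$ by $\lessapprox A/Q+N^2A^2=o(A)$ in $|\cdot|_s$. So \eqref{phys} remains valid in the final coordinates.

Write the $v$ component of the vector field of $H_{\rm res}$ as $\BB_\theta(v,v)$, with $\BB_\theta$ symmetric and real bilinear. One index of each monomial lies in the finite set $\Lambda$. Lemma \ref{lem:res}(i) therefore gives
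\begin{equation}\label{bil}
|\BB_\theta(v,w)|_s+|\partial_\theta\BB_\theta(v,w)|_s\lesssim N^{-1}|v|_{s-1}|w|_{s-1}.
\end{equation}

\section{Dynamics of the resonant model}\label{sec:dyn}

\subsection{The ladder}

By Lemma \ref{lem:res}(ii), the field $\BB_\theta(v,v)$ preserves the sequences supported on $\Lambda$, and on them it is generated by \eqref{ladder}. The coefficient of the $i$-th ladder monomial is $6\hat U_i+o(1)$, where $\hat U_i\ne0$ is the coefficient of $e^{\ii\theta_i}$ in the profile of $\TT$. By reflection symmetry it is the same for both signs.

In the variables $z_\xi=\sqrt{2|\xi|}\,v_\xi$ we have $\dot z=\ii\partial_{\bar z}H$, and these coefficients become $N^{-3/2}G_i$, where $G_i$ has a nonzero limit as $N\to\infty$. Put $g_i=|G_i|$ and
\begin{equation}\label{ansatz}
z_{K_i}=A\sqrt N\,q_i(\lambda t)\,e^{\ii\varphi_i},\qquad z_{\zeta_i^\pm}=A\sqrt N\,b_i(\lambda t)\,e^{\ii\psi_i}.
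\end{equation}
Given $\theta$ and $\varphi$, we determine $\psi_0,\dots,\psi_L$ successively from
\begin{equation}\label{phases}
\ii G_0e^{\ii(\theta_0+\varphi_0-2\psi_0)}=-g_0,\qquad \ii G_ie^{\ii(\theta_i+\psi_{i-1}-\psi_i-\varphi_i)}=-g_i .
\end{equation}
If $\dot\theta=\omega$ and $\dot\varphi_i=\Omega_{K_i}$, then $\dot\psi_i=\Omega_{\zeta_i^\pm}$ by \eqref{tune}. For real $q_i,b_i$, the equation $\dot v=\ii\Omega v+\BB_\theta(v,v)$ then becomes
\begin{equation}\label{ode}
\begin{aligned}
q_0'&=g_0b_0^2,& b_0'&=-g_0q_0b_0+g_1q_1b_1,\\
q_i'&=-2g_ib_{i-1}b_i,\qquad& b_i'&=-g_iq_ib_{i-1}+g_{i+1}q_{i+1}b_{i+1}\qquad(1\le i\le L),
\end{aligned}
\end{equation}
where the last term is absent for $i=L$.

\begin{lem}\label{lem:ode}
Let $\varrho>0$. The solution of \eqref{ode} with initial values
\[
q_0=0,\qquad q_1=\dots=q_L=\sqrt3\,\varrho,\qquad b_0=\dots=b_{L-1}=0,\qquad b_L=\varrho
\]
satisfies $|q_i(t)-\varrho|+|b_i(t)|\le Ce^{-\nu_0t}$ for all $i$ and all $t\ge0$. The constants $C,\nu_0>0$ are independent of large $N$.
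\end{lem}

\begin{proof}
The system has first integrals, which give
\[
q_0^2+\sum_{j\ge0}b_j^2=\varrho^2,\qquad q_i^2-2\sum_{j\ge i}b_j^2=\varrho^2\quad(i\ge1).
\]
So the orbit is bounded and $q_i\ge\varrho$ for $i\ge1$. Since $q_0$ is nondecreasing, $b_0$ vanishes on the limit set of the orbit. This set is invariant, so the equations give successively $b_1=\dots=b_L=0$ on it. Hence $b\to0$ and $q_i\to\varrho$ for all $i$.

The limiting matrix in the equation for $b$ is $\operatorname{diag}(-g_0\varrho,0,\dots,0)$ plus an antisymmetric tridiagonal matrix with nonzero entries next to the diagonal. An eigenvector whose eigenvalue has nonnegative real part must have $b_0=0$, and then it vanishes. So the convergence is exponential. Uniformity follows from the convergence of the $g_i$ and continuous dependence.
\end{proof}

We choose $\varrho=2M\kappa_0^{1/2-s}$. Let $v^{\rm app}$ be the sequence \eqref{ansatz} built from this solution, and let $v^\infty$ be the one with $q_i=\varrho$ and $b_i=0$. Then
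\begin{equation}\label{height}
K_0^s\,|v^\infty_{K_0}|=\sqrt2\,M+o(1).
\end{equation}
On the other hand, by \eqref{gain},
\begin{equation}\label{cost}
\lim_{N\to\infty}\|\mathsf W(v^{\rm app}(0))\|_s^2=\varrho^2\Big(\beta_L^{2s-1}+\frac32\sum_{i=1}^L\kappa_i^{2s-1}\Big)\le3M^2\Big(\frac4L\Big)^{s-1}\le\frac{\delta^2}{16}.
\end{equation}
The last inequality is our choice of $L$.

\subsection{The linearized equation}

\begin{lem}\label{lem:gap}
Let $D$ be a Hermitian matrix and $S$ a matrix of trace norm at most $M_1$. There are $\nu\in[\nu_0/2,\nu_0]$ and a Green function $G$ of $\partial_t-\ii D-S$ such that $\|G(t)\|\le Ce^{-\nu t-c|t|}$ on $\R$. The constants $C,c>0$ depend only on $M_1$ and $\nu_0$.
\end{lem}

\begin{proof}
In a suitable orthonormal basis $\ii D+S=D_1+T$, with $D_1$ diagonal and $T$ strictly upper triangular. The Hermitian part of this matrix is that of $S$. Hence $\sum|\operatorname{Re}(D_1)_{jj}|\le M_1$ and $\|T\|_{HS}\le2M_1$. At most $4M_1/\nu_0$ eigenvalues have real part below $-\nu_0/4$. So for some $\nu\in[\nu_0/2,\nu_0]$ and $c=c(M_1,\nu_0)\le\nu_0/8$, the strip $|\operatorname{Re}z+\nu|\le2c$ contains no eigenvalue.

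Carleman's inequality \cite[XI.6]{DS} states that $\|(1-T')^{-1}\|\le\exp(\frac12+\frac12\|T'\|_{HS}^2)$ for every nilpotent matrix $T'$. Taking $T'=(z-D_1)^{-1}T$, we see that $R(z)=(z-\ii D-S)^{-1}$ is uniformly bounded for $|\operatorname{Re}z+\nu|\le c$.

Let $G$ be the inverse Laplace transform of $R$ in this strip. With $R_0=(z-\ii D)^{-1}$ we have $R=R_0+R_0(S+SRS)R_0$. The first term gives $-e^{\ii Dt}\mathbf 1_{t<0}$. The matrix elements of the second are uniformly integrable on the lines $\operatorname{Re}z=-\nu\pm c$, because $\int\|R_0(z)x\|^2|dz|\le C\|x\|^2/\nu_0$ there, and likewise for $R_0^*$. Moving the contour to these two lines gives the bound.
\end{proof}

Let $\theta^*(t)$ and $\varphi(t)$ be $C^1$ functions such that
\begin{equation}\label{drift}
|\dot\theta^*-\omega|+\sum_i|\dot\varphi_i-\Omega_{K_i}|\lessapprox N^2A^2 .
\end{equation}
Define $v^{\rm app}(t)$ and $v^\infty(t)$ with these phases, through \eqref{ansatz} and \eqref{phases}. Let $X_Z(\theta)$ be the linear vector field of $Z$.

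\begin{prop}\label{prop:lin}
For large $N$ there is $\nu\in[\nu_0/2,\nu_0]$ with the following property. Put $\mathsf e(t)=e^{-\nu\lambda t}$. For every continuous $\theta(t)$, the equation
\begin{equation}\label{lin}
\dot w=\ii\Omega w+X_Z(\theta)w+2\BB_{\theta^*}(v^{\rm app},w)+f,\qquad t\ge0,
\end{equation}
has a linear solution operator satisfying $\sup_t|w|_s/\mathsf e\lesssim\lambda^{-1}\sup_t|f|_s/\mathsf e$.
\end{prop}

\begin{proof}
Without the term $\BB$, Duhamel's formula from $t=+\infty$ and Lemma \ref{lem:cluster} give the estimate for every $\nu\ge\nu_0/2$.

Next consider the equation with $v^\infty$ in place of $v^{\rm app}$. Since $v^\infty$ is axial, the equation splits into the sectors $|\xi_2|=kQ$. By Lemma \ref{lem:res}(i), the coupling vanishes for $k=0$ and has norm $O(\lambda/k)$ for $k\ge1$. A Neumann series handles all $k>k_*$, for a large constant $k_*$.

For $k\le k_*$, keep at first only the monomials with $|\ell|\le\ell_*$, where $\ell_*$ is another constant. By Lemma \ref{lem:res}, they couple a bounded number of variables $w_\xi^\pm$, none of them in a cluster. Moreover the moduli of their coefficients have sum at most $M_1\lambda$, also in the weighted norm, with $M_1$ independent of $\ell_*$. Each coefficient is a constant times $e^{\ii(\ell\cdot\theta^*\pm\varphi_i)}$.

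Regard these couplings as the edges of a graph. Around a simple cycle the phases add up to $\ell\cdot\theta^*+p\cdot\varphi$, with $(\ell,p)$ bounded. Conservation of momentum gives $\bk\cdot\ell+p\cdot K=0$, so $p=0$. Resonance then gives $\omega\cdot\ell=o(1)$, so $\ell=0$. We can therefore make all coefficients constant by multiplying each variable by a factor $e^{\ii(\ell\cdot\theta^*+p\cdot\varphi)}$ with bounded $(\ell,p)$.

By \eqref{drift}, the matrix of the resulting finite system is $\lambda(\ii D+S)+o(\lambda)$. Here $D$ is real and diagonal, $S$ has trace norm at most $M_1$, and both are constant and independent of $\theta^*,\varphi$. Lemma \ref{lem:gap} provides $\nu$ and a solution operator whose bound is independent of $\ell_*$. The omitted monomials give an operator of norm $O(\lambda e^{-c\ell_*})$. Choosing first $\ell_*$ and then $N$ large, we absorb both errors by a Neumann series. We take the real part to restore $w^-=\overline{w^+}$.

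Finally, $\BB_{\theta^*}(v^{\rm app}-v^\infty,\cdot)$ has norm $O(\lambda e^{-\nu_0\lambda t})$ by \eqref{bil}. For a large constant $T_0$, one more Neumann series solves \eqref{lin} on $[T_0/\lambda,\infty)$. We continue the solution back to $t=0$. By Gronwall's lemma this costs a factor $e^{CT_0}$.
\end{proof}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:tori}}\label{sec:proof}

\subsection{Approximation argument: proof of Proposition \ref{prop:trans}}

Let $\TT'$ be the torus given by Proposition \ref{prop:add} with the $\eta$ of \eqref{tune} and $r_i=\varrho\sqrt{N/(2K_i)}$. The number $\delta'$ is chosen after $N$, as small as needed. Property (a) follows from \eqref{phys} and \eqref{height}, since a single Fourier coefficient is continuous on $\HH^{s-1}$.

Let $\bu'$ be as in (b). Denote by $(\theta^*,y^*,v^*)$ its expression in the coordinates of \eqref{final}. Put $\varphi_i=\arg v^*_{K_i}$, define $v^{\rm app}$ and $v^\infty$ with these phases, and set $v^\sharp=v^*-v^\infty$. By Proposition \ref{prop:add}(i), for small $\delta'$ and all $t\ge0$,
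\[
|y^*|\le2A^2,\qquad |v^\sharp(t)|_{s-1}+|v^\sharp(0)|_s\lessapprox N^2A^2 .
\]
Moreover the transverse part of $v^*$ has $|\cdot|_{s-1}$ norm at most $A^3$. On our lattice the Cauchy--Schwarz inequality gives
\begin{equation}\label{l1}
\|w\|_{\ell^1}\lesssim N^{3/4}|w|_{s-1}.
\end{equation}
The equations of motion now give \eqref{drift}. Indeed, $Z$ and $H_{\rm ext}$ do not contribute to $\dot v^*_{K_i}$, the contribution of $H_{\rm res}$ is quadratic in the transverse part, and that of $H_{\ge4}$ is $\lessapprox N^2A^3$. Also $|\partial_yH_{\ge4}|\lessapprox A^2$.

We look for a solution of the form
\[
\theta=\theta^*+\vartheta,\qquad y=y^*+\upsilon,\qquad v=v^*+(v^{\rm app}-v^\infty)+w .
\]
Fix $0<\varsigma\le1/4$ with $5+3\varsigma<s$, and put $\epsilon=N^{-2-3\varsigma}$. Let $\mathcal K$ be the set of triples $(\vartheta,\upsilon,w)$, continuous in time for the norm $|\cdot|_{s-1}$, such that for $t\ge0$
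\[
|\vartheta|\le N^{-\varsigma}\epsilon\,\mathsf e,\qquad |\upsilon|\le N^{-2\varsigma}\lambda\epsilon\,\mathsf e,\qquad |w|_s\le\epsilon A\,\mathsf e .
\]
On $\mathcal K$ we have $v=O(A)$ and $v-v^*=O(A\mathsf e)$, both in $|\cdot|_{s-1}$ and in $\ell^1$. Also $y=o(N^{-8})$, so we remain in the domain of \eqref{final}.

Subtracting the equations of the reference solution, we find that $w$ must solve \eqref{lin}. We list the contributions to $|f|_s$, up to factors $N^{o(1)}$, using \eqref{tame}, \eqref{bil} and \eqref{l1}.
\begin{itemize}
\item The drift \eqref{drift} of the phases in $v^{\rm app}-v^\infty$ contributes $N^2A^3\mathsf e$.
\item Since $\BB_{\theta^*}(v^\infty,v^\infty)=0$, the term $H_{\rm res}$ contributes
\[
2\BB_{\theta^*}(v^{\rm app}-v^\infty,v^\sharp)+\BB_{\theta^*}(2v^\sharp+w,w)+(\BB_\theta-\BB_{\theta^*})(v,v).
\]
This is bounded by $(NA^3+\epsilon^2A^2)\mathsf e+\lambda A|\vartheta|$.
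\item The term $H_{\rm ext}$ depends on $v$ only through $v^\sharp+w$. It contributes $N^{3/4}\epsilon^2A^2\mathsf e$.
\item The term $Z$ contributes $(X_Z(\theta)-X_Z(\theta^*))v^*$, which is bounded by $A^3|\vartheta|$.
\item The term $H_{\ge4}$ and the negligible remainder contribute $N^2A^3\mathsf e+A|\upsilon|$.
\end{itemize}
Altogether
\[
|f|_s\lessapprox\big(N^{5+3\varsigma-s}+N^{-\varsigma}\big)\lambda\epsilon A\,\mathsf e .
\]
Let $w^+$ be the solution given by Proposition \ref{prop:lin}. Then $|w^+|_s\le\epsilon A\mathsf e$ for large $N$.

The other two equations are $\dot\upsilon=f_y$ and $\dot\vartheta=f_\theta$, where $f_y$ and $f_\theta$ are the differences of $-\partial_\theta H$ and of $\partial_yH$ between the two trajectories. They satisfy
\[
|f_y|\lessapprox(\epsilon^2A^2+A^3)\mathsf e,\qquad |f_\theta|\lessapprox|\upsilon|+A^2\mathsf e .
\]
The main terms in the first bound come from $Z$ and from the cubic part. Put $\upsilon^+=-\int_t^\infty f_y$ and $\vartheta^+=-\int_t^\infty f_\theta$. Then
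\[
|\upsilon^+|\lessapprox\big(N^{-3\varsigma}+N^{4+3\varsigma-s}\big)\lambda\epsilon\,\mathsf e,\qquad |\vartheta^+|\lessapprox\big(N^{-2\varsigma}+N^{3+3\varsigma-s}\big)\epsilon\,\mathsf e .
\]
So for large $N$ the map $(\vartheta,\upsilon,w)\mapsto(\vartheta^+,\upsilon^+,w^+)$ sends $\mathcal K$ into itself.

Give $\mathcal K$ the topology of locally uniform convergence, with the norm $|\cdot|_{s-1}$ for $w$. It is a closed convex set. The map is continuous by dominated convergence, since the sources depend continuously on the unknowns in this norm and have uniform exponential bounds. Its image is bounded in $|\cdot|_s$ and uniformly Lipschitz in time in $|\cdot|_{s-1}$, so it is relatively compact. The Schauder--Tychonoff theorem gives a fixed point, and thus a solution $\bu$ of \eqref{wave}.

The changes of coordinates are Lipschitz. Hence $\|\bu(t)-\bu'(t)\|_{s-1}\le Ce^{-\nu\lambda t}$, with $C$ depending on $N$ but not on $\bu'$. Since $\|\mathsf W(v)\|_{s-1}\le N^{s-1}|v|_{s-1}=O(1/N)$, formula \eqref{phys} gives $\dist_{s-1}(\bu(t),\TT)=o(1)$ uniformly for $t\ge0$. At $t=0$ we have $|v-v^{\rm app}|_s=o(A)$, so \eqref{phys} and \eqref{cost} give $\dist_s(\bu(0),\TT)\le\delta/4+o(1)$. For large $N$ the solution $\bu$ therefore $\delta/2$-follows $\TT$, as required. \qed

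\subsection{End of the proof}

Put $\TT_0=\TT$, $\delta_0=\delta$ and $Q_0=1$, with $\TT$ and $\delta$ as in Theorem \ref{thm:tori}. For $j\ge1$, apply Proposition \ref{prop:trans} to $\TT_{j-1},\delta_{j-1},Q_{j-1}$ with $M=j$. Call the output $\TT_j,\delta_j,Q_j,C_j,c_j$.

Fix $k$ and take any solution lying on $\TT_k$. Since $Q_{j-1}$ divides $Q_j$, we can apply property (b) successively for $j=k,k-1,\dots,1$. We obtain a solution $\bu^k$ which $\delta$-follows $\TT$ and satisfies
\begin{equation}\label{chain}
\dist_{s-1}(\bu^k(t),\TT_j)\le\delta_j+\sum_{i=1}^jC_ie^{-c_it},\qquad t\ge0,\quad 1\le j\le k .
\end{equation}
The data $\bu^k(0)$ are bounded in $\HH^s$. A subsequence converges weakly in $\HH^s$ and strongly in $\HH^{s-1}$. Let $\bu\in C(\R;\HH^s)$ be the solution with the limiting datum.

The tori are compact and the flow is continuous on $\HH^{s-1}$. So $\bu$ satisfies \eqref{follow}, and it satisfies \eqref{chain} for every $j$. For fixed $j$ and all large $t$, the right-hand side of \eqref{chain} is at most $2\delta_j$. Property (a) then gives $\|\bu(t)\|_s\ge j$. This proves Theorem \ref{thm:tori}.

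Theorem \ref{thm:main} follows by applying Theorem \ref{thm:tori}, with $\delta/2$, to a sufficiently small torus from Lemma \ref{lem:base}. \qed

\appendix

\section{The choice of the sites: proof of Lemma \ref{lem:sites}}\label{app:sites}

For $p=0$ the claim is (A2). Let $p\ne0$, and let $\Delta$ be a divisor with $|\Delta|\le1$. Put $Y_i=\sigma_i|j_i|$ for its external indices, and $\Sigma=\sum p_a/|K_a|$. By algebraic independence $|\Sigma|\asymp1/N$. Likewise each $P_\pm$ in \eqref{Ppm} is either of order $N$ or \emph{empty}, meaning that all its coefficients vanish. By \eqref{Ppm}, one of two cases occurs.
\begin{itemize}
\item[(I)] Every $Y_i$ equals $-P_++O(\ell_N)$ or $-P_-+O(\ell_N)$ and has order $N$. Then $\Delta\in\omega\cdot\ell+\Z+O(1/N)$.
\item[(II)] Up to the reflection $x_1\to-x_1$, the sum $P_-$ is empty and $\Delta=\phi-\mu$. If $\Delta$ is of the first kind, one of its indices is positive and $\gtrsim N$. Thus
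\[
\Delta=(\omega-\bk)\cdot\ell\pm(\Omega_j-j)+O(1/N),
\]
where the middle term may be absent.
\end{itemize}
For $\ell\ne0$ the claim follows from (A4) in case (I) and from (A2) in case (II).

Let $\ell=0$, and assume $|\Delta|\le c/N$ with $c$ small. In case (I) the integer parts in \eqref{Ppm} vanish, so $Y_i=-P_\pm$ exactly. In case (II), condition (A1) shows that all indices are positive and $\gtrsim N$. They are also $O(N)$, since $|\Sigma|\asymp1/N$. In both cases Lemma \ref{lem:asym} gives
\[
\Delta=\frac m2\Big(\Sigma+\sum_i\frac1{Y_i}\Big)+O(N^{-3}).
\]
We use the following observation. Suppose that the expression in parentheses vanishes at $K=\kappa$ when the $Y_i$ are replaced by rational linear forms in $K$. Then it vanishes identically. Comparing poles, and using $d\le2$ and $p\ne0$, we see that each $Y_i$ is a multiple of a single $K_a$.

\emph{Indices determined by $p$.} Suppose that $Y_i=-P_\pm$ for all $i$. This covers case (I), the case $d=0$, and the case $\mu=0$, $d=1$. The observation gives $P_\pm=p_a|K_a|$ with $p_a=1/p_a$. Then $j_i=K_a$, which is not external. So $|\Delta|\gtrsim1/N$ in these cases.

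\emph{One free index.} It remains to consider $d=1$ with $Y_1$ free, and $d=2$ with $Y_1+Y_2=-P_+$. The modulus of the expression in parentheses is comparable, respectively, to
\[
N^{-2}\,|Y_1+1/\Sigma|\qquad\text{and}\qquad N^{-3}\,|Y_1^2+P_+Y_1+P_+/\Sigma| .
\]
At $K=\kappa$ the quadratic has a double root only if $P_+\Sigma\equiv4$, that is, if $p$ has a single nonzero entry, equal to $\pm2$. In that case, either $|\Delta|\gtrsim1/N$ or the indices are $K_a\pm k$ with $k\ne0$. The finer expansion in Lemma \ref{lem:asym} then gives $|\Delta|\gtrsim k^2N^{-3}$.

In all other cases the roots $Y(K)$ are simple. They are smooth near $\kappa$ and homogeneous of degree one. It suffices to choose $K$ so that each real root is at distance at least $1/\log N$ from the allowed values of $Y_1$.

Suppose that $\nabla Y(\kappa)$ is rational. By Euler's identity the observation applies. For $d=1$ it gives $Y=-K_a/p_a$. This is an excluded index if $|p_a|=1$, and is at distance $1/|p_a|$ from $\Z$ if $|p_a|\ge2$ and $K_a\equiv1\pmod{p_a}$. For $d=2$ the roots are $c_1K_a$ and $c_2K_b$ with $c_1,c_2$ rational. If $a\ne b$, then $c_1=-p_a=-1/p_a$ and similarly for $c_2$, so both roots are excluded indices. If $a=b$, then $c_1+c_2\in\Z$ and $c_1c_2=1$, which is the double root already treated.

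It remains to handle the roots whose gradient has an irrational component. Fix $R\ge2$ and consider all $|p|\le R$. Choose $K^0=\kappa N+O(R!)$ with $|K_a^0|\equiv1\pmod{R!}$. For $z$ in a fixed integer box,
\[
Y(K^0+R!\,z)=Y(K^0)+R!\,\nabla Y(\kappa)\cdot z+o(1).
\]
Irrational rotations are equidistributed, uniformly in the starting point. So if the box is large enough, some $z$ keeps all these finitely many roots at distance at least $c_R>0$ from $\Z$. Letting $R$ tend to infinity slowly with $N$ finishes the proof.

We only used that the external indices differ from those $K_a$ with $p_a\ne0$. Hence the conclusion also holds for subsets of the sites. \qed

\section{Proof of Lemma \ref{lem:kam}}\label{app:kam}

Let $[\,\cdot\,]$ be the projection on the monomials $1$, $y_i$ and $|v_j|^2$. Since $0$ is a site, the only other monomials of degree at most $2$ with $\ell=0$ and zero momentum are $v_jv_{-j}$ and their conjugates. Their frequencies have modulus at least $1$ throughout the iteration.

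At step $k$ we have $\NN+P+E$ with $\|E\|\le\varepsilon_k=\varepsilon^{(3/2)^k}$. We shrink the domain by an amount of order $\epsilon_k=c2^{-k}$ and use the cutoff $L_k=2\epsilon_k^{-1}\log(1/\varepsilon_k)$. Let $\mathcal J$ be the operator which discards $[\,\cdot\,]$ and the modes $|\ell|>L_k$, and multiplies every other monomial by
\[
\frac{\phi}{\ii\max(\phi^2,\gamma_\ell^2)},\qquad \gamma_\ell=\frac{\jp\ell^{-\tau}}{2\mathsf M}.
\]
This operator is defined and Lipschitz for all parameters. Define $F$ and $G$ by
\[
F=\mathcal JG,\qquad G=E+\{P,F\}^{(\le2)},
\]
where the superscript denotes the part of degree at most $2$. Bracketing with $P$ raises the degree, so this system is triangular. Solving it in degrees $0,1,2$ gives $\|F\|+\|G\|\le(\mathsf ML_k)^{C'}\varepsilon_k$, with $C'$ depending only on $n,\rho,\tau$.

Put $\NN_+=\NN+[G]$. Define $P_++E_+$ as the Lie series of $(\NN+P+E)\circ\Phi_F-\NN_+$, in which $\{\NN,F\}$ is replaced by $[G]-G_{|\ell|\le L_k}$. Here $\Phi_F$ is the time-one flow of $F$, and $E_+$ is the part of degree at most $2$. It consists of the Fourier tail of $G$ and of terms at least quadratic in $E,F,G$. Therefore
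\[
\|E_+\|\le(\mathsf ML_k)^{C''}\varepsilon_k^2\le\varepsilon_{k+1},\qquad \|P_+-P\|\le(\mathsf ML_k)^{C''}\varepsilon_k\le\varepsilon_k^{2/3},
\]
provided that $C$ is large. The changes of $\omega$ and of $|j|\Omega_j$ are also at most $\varepsilon_k^{2/3}$. So the frequencies converge, for all parameters, with the stated bounds.

Suppose that the limits satisfy (A2) with $\gamma=1/\mathsf M$. At step $k$, the divisors with $|\ell|\le L_k$ differ from their limits by $O(L_k\varepsilon_k^{2/3})$. Hence they have modulus at least $\gamma_\ell$. The replacement made above is then an identity at every step, and the composition of the maps $\Phi_F$ converges to the required conjugation. \qed

\end{document}
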